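# A proof of the cross-product conjecture for linear extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cross-product conjecture of Brightwell, Felsner and Trotter (1995) for all finite posets. We also prove its four-parameter generalization, conjectured by Chan, Pak and Panova, and an extension to any number of marked elements. The proof uses only couplings of random order ideals and linear programming duality. In particular, it gives a proof of the Kahn–Saks inequality without mixed volumes.

## 1. Introduction

Let $P$ be a poset with $n$ elements. A *linear extension* of $P$ is an order-preserving bijection $L:P\to\{1,\dots,n\}$. Fix distinct $x,y,z\in P$. For $k,\ell\ge1$, let $F(k,\ell)$ be the number of linear extensions with
$$L(y)-L(x)=k,\qquad L(z)-L(y)=\ell .$$
In their work on the $\frac13$–$\frac23$ conjecture, Brightwell, Felsner and Trotter [BFT, Conj. 3.1] made the *cross-product conjecture*:
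$$F(k,\ell)\,F(k+1,\ell+1)\ \le\ F(k+1,\ell)\,F(k,\ell+1).\tag{CPC}$$

### Previous results

* Brightwell, Felsner and Trotter [BFT] proved the case $k=\ell=1$. They used it to obtain their bound $(5-\sqrt5)/10$ for balanced pairs.
* Chan, Pak and Panova [CPP1] proved (CPC) for posets of width two. For these posets they proved the stronger inequality (1.1) below, which they conjectured for all posets [CPP1, Conj. 1.5].
* For general posets, the best result was that the right side of (CPC) is at least $\frac12+\varepsilon$ times the left side [CPP2]. Here $\varepsilon$ depends on $n,k,\ell$ and tends to $0$ as $n\to\infty$. That paper also settles the case $F(k+2,\ell)=F(k,\ell+2)=0$.
* Virtanen [V] recently proved a consequence of (CPC) concerning the position of a single element.

The conjecture is listed as open in [ACPP].

### New results

**Theorem 1.1.** *For every finite poset $P$ and all distinct $x,y,z\in P$,*
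$$F(k,\ell)\,F(k',\ell')\ \le\ F(k',\ell)\,F(k,\ell')\qquad\text{for all } 1\le k\le k',\ \ 1\le \ell\le \ell'.\tag{1.1}$$
*In particular, the cross-product conjecture holds.*

*More generally, put $z_0=z$, and fix further distinct elements $z_1,\dots,z_t$ and positive integers $d_1,\dots,d_t$. Then (1.1) also holds if $F$ counts only the linear extensions with $L(z_i)-L(z_{i-1})=d_i$ for $1\le i\le t$.*

The restriction to positive gaps is necessary: the version of (1.1) for gaps of arbitrary sign is false [CPP2].

**Corollary 1.2** (Kahn–Saks inequality [KS]). *Let $N(m)$ count the linear extensions with $L(z)-L(x)=m$. Then $N(m)^2\ge N(m-1)N(m+1)$ for $m\ge2$.*

Indeed, as observed in [CPP1, §3.1], adjoining an isolated element $y$ gives $F(k,\ell)=N(k+\ell-1)$. The proof in [KS] uses the Alexandrov–Fenchel inequality, and the lack of a combinatorial proof is noted in [CPP1, §11.3]. Our proof is elementary, though it is not an injection.

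### Outline and sources

As in [BFT] and [CPP1], we cut each linear extension at $y$. This gives
$$F(k+1,\ell+1)=\sum_I\alpha_k(I)\,\beta_\ell(I),$$
where $I$ is the ideal of unmarked elements preceding $y$.

Section 2 proves local inequalities for the weights $\alpha_k$ and $\beta_\ell$. When $k$ increases by one and $\ell$ is fixed, the random ideal $I$ need not increase stochastically. Sections 3 and 4 show, however, that it can be coupled so as to *gain at most one element*. Section 5 chooses such a coupling that loses as few elements as possible, and derives (CPC) from the dual solution of this transport problem. Section 6 assembles the proof.

Conditions (L2) and (L3) below abstract the endpoint inequalities that Virtanen [V] derives from Fishburn's inequality [Fi]. Lemma 3.1 is Virtanen's coupling in this abstract setting. The last step of Proposition 3.2 is the inductive argument of Feder and Mihail [FM]. We prove all of these in the form needed. The only outside tools are linear programming duality, the weighted form of Hall's theorem, and basic facts about finite Markov chains.

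## 2. Left and right pairs

Let $Q$ be a finite poset. An *ideal* is a down-closed subset of $Q$. For ideals $A\subseteq B$, the *interval* $\mathcal L=[A,B]$ is the set of ideals $I$ with $A\subseteq I\subseteq B$. We write $I+c$ for $I\cup\{c\}$ when $c\notin I$, and $I-v$ for $I\setminus\{v\}$ when $v\in I$. An *edge* of $\mathcal L$ is a pair $(I,I+c)$ of members of $\mathcal L$. We write
$$I\trianglelefteq I'\quad\text{if}\quad I\subseteq I'\ \text{ and }\ |I'\setminus I|\le1 .$$

Functions on $\mathcal L$ are extended by zero. Thus $a(I-v)=0$ unless $v\in I$ and $I-v\in\mathcal L$, and similarly for $b(I+w)$. For ideals $I$ define
$$(Ua)(I)=\sum_v a(I-v),\qquad (Db)(I)=\sum_w b(I+w).$$
For a nonzero function $f\ge0$, let $[f]$ be the probability measure proportional to $f$.

**Definition.** Let $a_0,a_1$ be strictly positive functions on $\mathcal L$, and put
$$r(I)=\frac{a_1(I)}{a_0(I)},\qquad \rho_v(I)=\frac{a_0(I-v)}{a_1(I)} .$$
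We call $(a_0,a_1)$ a *left pair* if every edge $(I,I+c)$ of $\mathcal L$ satisfies:

* **(L1)** $r(I)\le r(I+c)$;
* **(L2)** $\rho_v(I)\ge\rho_v(I+c)$ for all $v\ne c$;
* **(L3)** $\sum_v\rho_v(I)\le\sum_v\rho_v(I+c)$.

Dually, let $b_0,b_1$ be strictly positive functions on $\mathcal L$, and put
$$s(I)=\frac{b_1(I)}{b_0(I)},\qquad \sigma_w(I)=\frac{b_0(I+w)}{b_1(I)} .$$
We call $(b_0,b_1)$ a *right pair* if every edge satisfies:

* **(R1)** $s(I)\ge s(I+c)$;
* **(R2)** $\sigma_w(I)\le\sigma_w(I+c)$ for all $w\ne c$;
* **(R3)** $\sum_w\sigma_w(I)\ge\sum_w\sigma_w(I+c)$.

A *left sequence of length $m$* is a sequence $(a_0,\dots,a_m)$ whose consecutive pairs are left pairs. *Right sequences* are defined in the same way. A function $\gamma$ is *steady* if $(\gamma,\gamma)$ is a left pair.

Reversing the order of $Q$ and taking complements exchanges left and right. So each statement in this section has a right-hand version, which we use without further comment.

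Since $\rho_c(I)=0$, condition (L3) is equivalent to
$$\sum_{v\ne c}\bigl(\rho_v(I)-\rho_v(I+c)\bigr)\ \le\ \rho_c(I+c).\tag{2.1}$$
The summands are nonnegative by (L2).

We will twice use the following consequence. Let $f_v,f'_v\ge0$ be numbers such that, for every $v\ne c$, we have $f_v\le f'_c$, and also $f_v\le f'_v$ whenever $\rho_v(I+c)>0$. Then
$$\sum_v\rho_v(I)f_v\ \le\ \sum_v\rho_v(I+c)f'_v .\tag{2.2}$$
To see this, write $\rho_v(I)=\rho_v(I+c)+(\rho_v(I)-\rho_v(I+c))$ for $v\neq c$, and apply (2.1).

**Lemma 2.1** (Restriction). *The restriction of a left pair to a subinterval $[A',B']$ is a left pair.*

*Proof.* Restriction replaces $\rho_v$ by zero for $v\in A'$ and leaves the other $\rho_v$ unchanged. This preserves (L1) and (L2), and only removes nonnegative terms from the left side of (2.1). ∎

**Lemma 2.2** (Propagation). *Let $(a_0,a_1)$ be a left pair on $\mathcal L=[A,B]$. Define $a_2$ on $\mathcal L$ by $a_2(A)=\varepsilon$ and $a_2(I)=(Ua_1)(I)$ for $I\ne A$. Then $(a_1,a_2)$ is a left pair for all sufficiently small $\varepsilon>0$.*

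*Proof.* The sum $\sum_v a_1(I-v)/a_2(I)$ is $0$ at $A$ and $1$ elsewhere, so (L3) holds. On edges starting at $A$, (L2) is trivial, and (L1) holds for small $\varepsilon$.

Fix an edge $(K,K+c)$ with $K\ne A$. Let $r$ and $\rho$ refer to the given pair $(a_0,a_1)$. For $I\neq A$ we have
$$\frac{a_2(I)}{a_1(I)}=\sum_v\rho_v(I)\,r(I-v).$$
So (L1) for the new pair follows from (2.2), with $f_v=r(K-v)$ and $f'_v=r(K+c-v)$.

It remains to prove (L2). Put
$$R=\{w:K-w\in\mathcal L\},\qquad t_w=\frac{a_1(K+c-w)}{a_1(K-w)}\quad(w\in R).$$
Note that $t_w=0$ exactly when $w<c$. Also, if $w\ne c$ and $K+c-w\in\mathcal L$, then $w\in R$. We must show that $t_w\le a_2(K+c)/a_2(K)$ for all $w\in R$.

Choose $v\in R$ with $t_v$ maximal. We may assume $t_v>0$. Since
$$a_2(K+c)=a_1(K)+\sum_{w\in R}t_w\,a_1(K-w),$$
it suffices to prove
$$\sum_{w\in R\setminus\{v\}}(t_v-t_w)\,\frac{a_1(K-w)}{a_1(K)}\ \le\ 1.\tag{2.3}$$

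For $w\in R\setminus\{v\}$ we have
$$a_0(K+c-v-w)\le t_w\,a_0(K-v-w).$$
Indeed, both sides vanish if $w<c$, and otherwise this is the instance $\rho_v(K+c-w)\le\rho_v(K-w)$ of (L2). Hence
$$\rho_w(K-v)-\rho_w(K+c-v)=\frac{t_v\,a_0(K-v-w)-a_0(K+c-v-w)}{a_1(K+c-v)}\ \ge\ \frac{(t_v-t_w)\,a_0(K-v-w)}{a_1(K+c-v)} .$$
Summing over $w$ and applying (2.1) to the edge $(K-v,K+c-v)$ gives
$$\sum_{w\in R\setminus\{v\}}(t_v-t_w)\,\frac{a_0(K-v-w)}{a_0(K-v)}\ \le\ 1.$$
Finally, the instance $\rho_v(K)\le\rho_v(K-w)$ of (L2) says that
$$\frac{a_1(K-w)}{a_1(K)}\le\frac{a_0(K-v-w)}{a_0(K-v)}.$$
Since $t_v\ge t_w$, this proves (2.3). ∎

Let $e(I)$ be the number of linear extensions of the subposet $I$, with $e(\varnothing)=1$. The next statement is a consequence of Fishburn's inequality [Fi]. The preceding argument also proves it directly.

**Corollary 2.3.** *The function $e$ is steady on $[\varnothing,Q]$.*

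*Proof.* We have $Ue=e$ on nonempty ideals, so (L1) and (L3) are immediate for $(e,e)$. The proof above of (L2) on $(K,K+c)$ uses the hypotheses on $(a_0,a_1)$ only for edges whose larger ideal has size $|K|$. Taking $a_0=a_1=e$ there proves (L2) by induction on $|K|$. ∎

The weights arising from posets may vanish. The next lemma lets us approximate them by positive ones.

**Lemma 2.4** (Extension). *Let $\mathcal L=[A,B]\subseteq\mathcal L'=[A,B']$ and $d=|B'\setminus B|$.*

*(a) If $\gamma$ is steady on $\mathcal L$, its extension by zero is a limit of steady functions on $\mathcal L'$.*

*(b) If $a$ is the last term of a left sequence of length $m+d$ on $\mathcal L$, its extension by zero is a limit of last terms of left sequences of length $m$ on $\mathcal L'$.*

*Proof.* By iteration we may assume $B'=B+c$. Let $(a_0,\dots,a_{m+1})$ be a left sequence on $\mathcal L$. Given positive numbers $\varepsilon_j$, define, for $1\le j\le m+1$ and $I\in\mathcal L'$,
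$$\hat a_j(I)=\begin{cases}a_j(I),&c\notin I,\\ \varepsilon_j\,a_{j-1}(I-c),&c\in I.\end{cases}$$
Fix $j\ge2$, and let $\hat r,\hat\rho$ refer to the pair $(\hat a_{j-1},\hat a_j)$. Conditions (L1)–(L3) hold on the edges of $\mathcal L$.

The map $I\mapsto I-c$ identifies $\{I\in\mathcal L':c\in I\}$ with a subinterval of $\mathcal L$. Let $r^\circ,\rho^\circ$ refer to the restriction of $(a_{j-2},a_{j-1})$ to this subinterval. For $c\in I$ and $v\ne c$,
$$\hat r(I)=\frac{\varepsilon_j}{\varepsilon_{j-1}}\,r^\circ(I-c),\qquad \hat\rho_v(I)=\frac{\varepsilon_{j-1}}{\varepsilon_j}\,\rho^\circ_v(I-c),\qquad \hat\rho_c(I)=\frac1{\varepsilon_j}.$$
By Lemma 2.1, (L1)–(L3) therefore hold on the edges whose two ends both contain $c$.

It remains to treat the edges $(I,I+c)$. On these, (L3) holds once $\varepsilon_j$ is small. Note also that for $v\ne c$, $\hat\rho_v(I+c)>0$ implies $\hat\rho_v(I)>0$.

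For (a), take all $a_j=\gamma$ and all $\varepsilon_j=\varepsilon$. Then the $\hat a_j$ coincide, and $\hat\rho_v(I+c)\in\{0,\hat\rho_v(I)\}$ for $v\ne c$. So (L1) and (L2) hold.

For (b), take $\varepsilon_j=\varepsilon^{m+2-j}$. As $\varepsilon\to0$ we have $\hat r(I+c)\to\infty$ and $\hat\rho_v(I+c)\to0$ for $v\neq c$. So (L1) and (L2) hold for small $\varepsilon$.

In both cases $\hat a_{m+1}$ tends to the extension of $a_{m+1}$ by zero. ∎

## 3. Two monotone couplings

**Lemma 3.1** (after Virtanen [V]). *Let $(a_0,a_1)$ be a left pair and $(b_0,b_1)$ a right pair on $[A,B]$. Let $\mu_h$ be $[a_1b_1]$ conditioned on $|I|=h$. For $|A|\le h<|B|$, there is a coupling of $I\sim\mu_h$ and $I'\sim\mu_{h+1}$ with $I\subset I'$.*

*Proof.* On the ideals of a given size, consider the continuous-time Markov chain with moves
$$I\to I-v+w\quad\text{at rate}\quad\rho_v(I)\,\sigma_w(I)\qquad(v\not<w).$$
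For such a move $I\to J$, the product of $a_1(I)b_1(I)$ and the rate is $a_0(I\cap J)\,b_0(I\cup J)$. This is symmetric in $I$ and $J$, so the chain is reversible with respect to $\mu_h$.

The chain is also irreducible. To move from $I$ towards any other $J$ of the same size, take $v$ maximal in $I\setminus J$ and $w$ minimal in $J\setminus I$. So $\mu_h$ is its unique stationary law.

We couple the chains for sizes $h$ and $h+1$. From the state $(I,I+c)$, for $v,w\ne c$ with $v\not<w$, make the following joint moves.

| | new state | rate |
|---|---|---|
| (i) | $(I-v+w,\ I+c-v+w)$ | $\rho_v(I+c)\,\sigma_w(I)$ |
| (ii) | $(I-v+w,\ I+w)$ | $(\rho_v(I)-\rho_v(I+c))\,\sigma_w(I)$ |
| (iii) | $(I-v+c,\ I+c-v+w)$ | $\rho_v(I+c)\,(\sigma_w(I+c)-\sigma_w(I))$ |

These give both chains the correct rates for all exchanges not involving $c$.

If a move (ii) has positive rate, then $c\not<w$. By (2.1) and (R2), the sum over $v$ of the rates (ii) is at most $\rho_c(I+c)\sigma_w(I+c)$. This is the rate of the move $I+c\to I+w$.

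Dually, if a move (iii) has positive rate, then $v\not<c$. The sum over $w$ of the rates (iii) is at most $\rho_v(I)\sigma_c(I)$. This is the rate of the move $I\to I-v+c$.

Let each chain make these moves involving $c$ alone, at the remaining rates. Every move preserves inclusion. Any stationary law of the coupled chain is the required coupling. ∎

**Proposition 3.2.** *Let $\gamma$ be steady and let $(b_{-1},b_0,b_1)$ be a right sequence on $\mathcal L$. Then there is a coupling of $I\sim[\gamma b_1]$ and $I'\sim[\gamma b_0]$ with $I\trianglelefteq I'$.*

*Proof.* Put $S=\gamma b_1$ and $T=\gamma b_0$. Let $\rho$ refer to $(\gamma,\gamma)$ and $\sigma$ to $(b_0,b_1)$.

A *box* is a triple $\mathcal X=(\mathcal M,i,j)$, where $\mathcal M=[A,B]$ is a subinterval of $\mathcal L$ and $i\le j$ are integers. A box has two sides.

* On the $S$-side, an ideal $I$ has *height* $|I|$ and weight $S(I)$.
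* On the $T$-side, an ideal $I$ has height $|I|-1$ and weight $T(I)$.

Each side consists of the $I\in\mathcal M$ whose height lies in $[i,j]$. Let $S(\mathcal X)$ and $T(\mathcal X)$ be the total weights of the two sides. Unless both vanish, put
$$\tau(\mathcal X)=T(\mathcal X)/S(\mathcal X)\in[0,\infty].$$

We prove the following claim by induction on $|B\setminus A|+(j-i)$.

> If $S(\mathcal X)>0$ and $T(\mathcal X)>0$, then the normalized measures $\mathbb P_S$ and $\mathbb P_T$ on the two sides of $\mathcal X$ have a coupling with $I\trianglelefteq I'$.

The proposition is the case where $\mathcal M=\mathcal L$ and $[i,j]$ contains all heights.

*Step 1: monotonicity in the height.* For every subinterval $\mathcal M=[A,B]$,
$$\tau(\mathcal M,i',j')\ge\tau(\mathcal M,i,j)\qquad\text{if } i'\le i,\ j'\le j,\tag{3.1}$$
provided both sides are defined. This step does not use the induction.

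It suffices to show that $\tau(\mathcal M,h,h)$ is nonincreasing for $|A|-1\le h\le|B|$. Its values at the two ends are $\infty$ and $0$. For the other $h$, restrict all functions to $\mathcal M$ using Lemma 2.1. Sum $\gamma(I)b_0(I+w)$ in two ways over the edges $(I,I+w)$ of $\mathcal M$ with $|I|=h$. This gives
$$\tau(\mathcal M,h,h)=\frac{\mathbb E_{[S]}\bigl[\sum_w\sigma_w(I)\ \big|\ |I|=h\bigr]}{\mathbb E_{[T]}\bigl[\sum_v\rho_v(I)\ \big|\ |I|=h+1\bigr]},$$
where all quantities refer to the restricted functions. Lemma 3.1 applies to both $S$ and $T$. So the numerator is nonincreasing in $h$ by (R3), and the denominator is nondecreasing by (L3). This proves (3.1).

*Step 2: splitting a box.* We split $\mathcal X$ into two smaller boxes $\mathcal X^+$ and $\mathcal X^-$ in either of two ways.

* For $i\le h<j$, the *height split* is $\mathcal X^+=(\mathcal M,i,h)$, $\mathcal X^-=(\mathcal M,h+1,j)$.
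* For $w\in B\setminus A$, the *element split* is $\mathcal X^\pm=(\mathcal M^\pm,i,j)$. Here $\mathcal M^+=\{I\in\mathcal M:w\in I\}$ and $\mathcal M^-=\{I\in\mathcal M:w\notin I\}$, both of which are intervals.

We claim that every split satisfies
$$\mathbb P_T(\mathcal X^+)\ge\mathbb P_S(\mathcal X^+).\tag{3.2}$$
This is trivial unless $S(\mathcal X^+)>0$ and $T(\mathcal X^-)>0$, so assume both. Then (3.2) is equivalent to $\tau(\mathcal X^+)\ge\tau(\mathcal X^-)$. For height splits this is (3.1).

For the element split at $w$, put
$$\Phi_S=\sum_{\substack{I\in\mathcal M^+\\ i\le|I|\le j}}\gamma(I-w)\,b_1(I),\qquad \Phi_T=\sum_{\substack{I\in\mathcal M^+\\ i+1\le|I|\le j+1}}\gamma(I-w)\,b_0(I).$$
Let $\mathcal Y=(\mathcal M^-,i-1,j-1)$.

We first check positivity. Let $p$ be the least size of an ideal in $\mathcal M^+$, and $q$ the greatest size of an ideal in $\mathcal M^-$. The ideals $I\in\mathcal M^+$ with $I-w\in\mathcal M^-$ form an interval, and their sizes run from $p$ to $q+1$. Our two assumptions give $p\le j$ and $i+1\le q$. Hence $\Phi_S>0$ and $\Phi_T>0$. It follows that both sides of $\mathcal X^+$ and of $\mathcal Y$ have positive weight, so the induction hypothesis applies to these two boxes.

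For $I\trianglelefteq I'$ in $\mathcal M^+$, (L2) gives $\rho_w(I)\ge\rho_w(I')$. Integrating over the coupling for $\mathcal X^+$ gives
$$\Phi_S/S(\mathcal X^+)\ge\Phi_T/T(\mathcal X^+).$$

For $J\trianglelefteq J'$ in $\mathcal M^-$ we have
$$\frac{b_1(J+w)}{b_1(J)}\le\frac{b_0(J'+w)}{b_0(J')}.$$
This is trivial if $J+w$ is not an ideal. Otherwise it is (R1) when $J'=J$, and it is the instance $\sigma_c(J)\le\sigma_c(J+w)$ of (R2) when $J'=J+c$. Integrating over the coupling for $\mathcal Y$ gives
$$\Phi_S/S(\mathcal Y)\le\Phi_T/T(\mathcal Y).$$

Together with (3.1), these two inequalities yield
$$\tau(\mathcal X^+)\ge\Phi_T/\Phi_S\ge\tau(\mathcal Y)\ge\tau(\mathcal X^-).$$
This proves (3.2).

*Step 3: the coupling.* Suppose first that the $S$-side consists of a single ideal $I$. By (3.2), every $I'$ on the $T$-side contains $I$ and has height at most $|I|$. That is, $I\trianglelefteq I'$, and we are done.

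Otherwise, let $\mathcal A$ be a subset of the $S$-side. Let $\mathcal A'$ be the set of $I'$ on the $T$-side with $I\trianglelefteq I'$ for some $I\in\mathcal A$. By the weighted Hall theorem, it suffices to prove $\mathbb P_S(\mathcal A)\le\mathbb P_T(\mathcal A')$.

On the $S$-side, the sum of the indicators of $\mathcal X^+$ over all splits is
$$(|I|-|A|)+(j-|I|),$$
a constant. So the $\mathbb P_S$-covariances of these indicators with $\mathbf 1_{\mathcal A}$ sum to zero. Some of the indicators are nonconstant. Hence there is a split with
$$0<\mathbb P_S(\mathcal X^+)<1\qquad\text{and}\qquad \mathbb P_S(\mathcal A\mid\mathcal X^+)\ge\mathbb P_S(\mathcal A\mid\mathcal X^-).$$
By (3.2) and then the induction hypothesis,
$$\mathbb P_S(\mathcal A)\ \le\ \sum_\pm\mathbb P_T(\mathcal X^\pm)\,\mathbb P_S(\mathcal A\mid\mathcal X^\pm)\ \le\ \sum_\pm\mathbb P_T(\mathcal X^\pm)\,\mathbb P_T(\mathcal A'\mid\mathcal X^\pm)=\mathbb P_T(\mathcal A').$$
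Terms with $\mathbb P_T(\mathcal X^\pm)=0$ are omitted. ∎

## 4. Gaining at most one element

**Proposition 4.1.** *Let $\mathcal L=[A,B]\subseteq\mathcal N=[A_0,B]$ and $d=|A\setminus A_0|$. Let $\gamma$ be steady on $\mathcal N$, and let $\alpha_k$ be the restriction of $U^k\gamma$ to $\mathcal L$. Let $\beta$ be the last term of a right sequence of length $d+1$ on $\mathcal L$. Then:*

*(a) $(\alpha_0,\dots,\alpha_d)$ is a left sequence on $\mathcal L$.*

*(b) For $0\le k<d$, there is a coupling of $I\sim[\alpha_k\beta]$ and $I'\sim[\alpha_{k+1}\beta]$ with $|I'\setminus I|\le1$.*

*Proof.* (a) Apply Lemma 2.2 repeatedly on $\mathcal N$, starting from $(\gamma,\gamma)$. The function obtained after $k$ applications agrees with $U^k\gamma$ at all $I\in\mathcal N$ with $|I\setminus A_0|\ge k$. For $k\le d$ this includes all of $\mathcal L$. Now apply Lemma 2.1.

(b) By Lemma 2.4(b), there is a right pair $(b_{-1},b_0)$ on $\mathcal N$ with $b_0$ arbitrarily close to the extension of $\beta$ by zero. By Lemma 2.2, we can continue it to a right sequence with
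$$b_j=Db_{j-1}+\varepsilon_j\mathbf 1_{\{B\}}\qquad(1\le j\le k+1),$$
where the $\varepsilon_j>0$ are arbitrarily small. Define Markov kernels $\Pi_j$ on $\mathcal N$ by
$$\Pi_j(J,J+w)=\frac{b_{j-1}(J+w)}{b_j(J)}\quad(J\ne B),\qquad \Pi_j(B,B)=1.$$

We first show that steps of $\Pi_j$ from two ideals related by $\trianglelefteq$ can be coupled so as to preserve this relation. It suffices to consider an edge $(J,J+c)$. If $J+c=B$, both ideals move to $B$. Otherwise, let $\sigma$ refer to $(b_{j-1},b_j)$. For each $w\ne c$:

* with probability $\sigma_w(J)$, add $w$ to both ideals;
* with probability $\sigma_w(J+c)-\sigma_w(J)$, add $c$ to $J$ and add $w$ to $J+c$.

These probabilities are nonnegative by (R2). Those of the second kind sum to $\sigma_c(J)$, so the marginals are correct.

Consequently, steps of $\Pi_j$ can also be coupled so as to preserve the relation $|J'\setminus J|\le1$. Indeed, put $K=J\cap J'$. Then $K\trianglelefteq J'$, and $K$ is joined to $J$ by an increasing path of edges. Gluing the couplings just constructed gives successors with $K_*\trianglelefteq J'_*$ and $K_*\subseteq J_*$. Hence $|J'_*\setminus J_*|\le1$.

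Now apply Proposition 3.2 to $\gamma$ and $(b_{k-1},b_k,b_{k+1})$. It gives $J'\sim[\gamma b_{k+1}]$ and $J\sim[\gamma b_k]$ with $J'\subseteq J$. Apply $\Pi_{k+1}$ to $J'$ alone, after which $|J'\setminus J|\le1$. Then apply $\Pi_k,\dots,\Pi_1$ to both ideals, preserving this relation. Call the results $I$ and $I'$.

It remains to identify their laws. Regarding functions as measures, we have, for any $f\ge0$,
$$(f\,b_j)\,\Pi_j=(Uf)\,b_{j-1}+\varepsilon_j\,f(B)\,\mathbf 1_{\{B\}} .$$
So the laws of $I$ and $I'$ are the normalizations of
$$(U^k\gamma)\,b_0+\eta\,\mathbf 1_{\{B\}}\qquad\text{and}\qquad(U^{k+1}\gamma)\,b_0+\eta'\,\mathbf 1_{\{B\}},$$
where $\eta,\eta'\to0$ as all $\varepsilon_j\to0$. Let $b_0\to\beta$ and $\varepsilon_j\to0$, and take a convergent subsequence of the couplings. ∎

## 5. From the coupling to the cross-product inequality

**Proposition 5.1.** *Let $(\alpha_0,\alpha_1)$ be a left pair and $(\beta_0,\beta_1)$ a right pair on $\mathcal L$. Put $F_{ij}=\sum_I\alpha_i(I)\beta_j(I)$. Suppose there is a coupling of $I\sim[\alpha_0\beta_0]$ and $I'\sim[\alpha_1\beta_0]$ with $|I'\setminus I|\le1$. Then*
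$$F_{00}F_{11}\le F_{10}F_{01}.$$

*Proof.* Let $r,\rho$ refer to $(\alpha_0,\alpha_1)$, and $s,\sigma$ to $(\beta_0,\beta_1)$. We will construct functions $G_i$ with mean $F_{i1}/F_{i0}$ under $[\alpha_i\beta_0]$, and a coupling under which $G_1(I')\le G_0(I)$ always holds.

*Step 1: dual potentials.* Call a pair $(I,I')\in\mathcal L^2$ *allowed* if $|I'\setminus I|\le1$, and define its *cost* to be $|I\setminus I'|$. Among the couplings supported on allowed pairs, choose one, $\pi$, of minimal expected cost. Linear programming duality gives functions $\varphi_0,\varphi_1:\mathcal L\to\mathbb R$ with
$$\varphi_1(I')-\varphi_0(I)\le|I\setminus I'|$$
for all allowed pairs, and with equality on the support of $\pi$. In particular,
$$\varphi_1(K')\le\varphi_0(K)\qquad\text{whenever }K\trianglelefteq K'.\tag{5.1}$$
Moreover,
$$\varphi_i(K)\le\varphi_i(K+c)+1\qquad\text{for every edge }(K,K+c)\text{ and }i=0,1.\tag{5.2}$$

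To prove (5.2), note that both marginals of $\pi$ have full support. For $i=0$, take a pair $(K,I')$ in the support of $\pi$ and compare it with $(K+c,I')$. For $i=1$, take a pair $(I,K+c)$ in the support and compare it with $(I,K)$. In each case the second pair is allowed, and its cost is larger by at most $1$.

Call an edge *$i$-steep* if equality holds in (5.2). Call a pair $K\trianglelefteq K'$ *tight* if equality holds in (5.1).

If $(I,I')$ lies in the support of $\pi$ and $K=I\cap I'$, then
$$\varphi_1(I')\le\varphi_0(K)\le\varphi_0(I)+|I\setminus K|=\varphi_1(I').$$
So equality holds throughout, and we obtain:

> $(\ast)$ The pair $(K,I')$ is tight, and $K$ is joined to $I$ by an increasing path of $0$-steep edges.

*Step 2: the test functions.* Let $W_i(J)$ be the set of $w$ for which $(J,J+w)$ is an $i$-steep edge. When this set is nonempty, put
$$\theta_i(J)=\Bigl(\sum_{w\in W_i(J)}\sigma_w(J)\Bigr)^{-1}=\frac{\beta_1(J)}{\sum_{w\in W_i(J)}\beta_0(J+w)}.$$
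Define
$$G_i(I)=s(I)\,\mathbf 1\{W_i(I)=\varnothing\}+\sum_{v:\ (I-v,\,I)\text{ is $i$-steep}}\frac{\alpha_i(I-v)}{\alpha_i(I)}\,\theta_i(I-v).\tag{5.3}$$
Grouping the steep edges by their lower ends $J$, we get
$$\sum_I\alpha_i(I)\beta_0(I)G_i(I)=\sum_{J:\,W_i(J)=\varnothing}\alpha_i(J)\beta_1(J)+\sum_{J:\,W_i(J)\ne\varnothing}\alpha_i(J)\beta_1(J)=F_{i1}.\tag{5.4}$$

*Step 3: if $(K,K+c)$ is $0$-steep, then $G_0(K)\le G_0(K+c)$.*

We use the following consequence of (5.2). If one two-edge increasing path between two ideals consists of $0$-steep edges, then so does any other.

We first show that for every $0$-steep edge $(J,J+u)$,
$$W_0(J+u)\ne\varnothing\quad\Longrightarrow\quad\theta_0(J)\le\theta_0(J+u).\tag{5.5}$$
Let $N$ be the set of $w\notin W_0(J)$ with $J+w\in\mathcal L$. Then $u\notin N$. By the observation above, $N$ is disjoint from $W_0(J+u)$. Hence (R2) and (R3) give
$$\sum_{w\in W_0(J+u)}\sigma_w(J+u)\ \le\ \sum_w\sigma_w(J+u)-\sum_{w\in N}\sigma_w(J+u)\ \le\ \sum_w\sigma_w(J)-\sum_{w\in N}\sigma_w(J)=\sum_{w\in W_0(J)}\sigma_w(J).$$
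This is (5.5).

Now let $(K,K+c)$ be $0$-steep. Put $f_v=\theta_0(K-v)$ if $(K-v,K)$ is a $0$-steep edge, and $f_v=0$ otherwise. Define $f'_v$ in the same way with $K+c$ in place of $K$. Then $f'_c=\theta_0(K)$, and (5.5) gives $f_v\le f'_c$.

Suppose $f_v>0$ and $\rho_v(K+c)>0$. The path $K-v,\,K,\,K+c$ is $0$-steep, and hence so is the path $K-v,\,K+c-v,\,K+c$. Therefore $f_v\le f'_v$ by (5.5).

So (2.2) applies. Since $c\in W_0(K)$, the first term of $G_0(K)$ vanishes. Using also (L1), we get
$$G_0(K)=r(K)\sum_v\rho_v(K)f_v\ \le\ r(K+c)\sum_v\rho_v(K+c)f'_v\ \le\ G_0(K+c).$$

*Step 4: if $(K,K')$ is tight, then $G_1(K')\le G_0(K)$.*

We first show that every tight pair $(J,J')$ satisfies
$$W_0(J)\subseteq W_1(J'),\qquad\text{and}\qquad\theta_1(J')\le\theta_0(J)\ \text{ if } W_0(J)\ne\varnothing.\tag{5.6}$$
Let $w\in W_0(J)$. By (5.1),
$$\varphi_1(J+w)\le\varphi_0(J+w)=\varphi_1(J')-1.$$
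So $J'\ne J+w$, which means $w\notin J'$. Thus $J'+w\in\mathcal L$ and $J+w\trianglelefteq J'+w$. Again by (5.1),
$$\varphi_1(J'+w)\le\varphi_0(J+w)=\varphi_1(J')-1.$$
By (5.2), $w\in W_1(J')$. Also $\sigma_w(J)\le\sigma_w(J')$ by (R2). This proves (5.6).

Now let $(K,K')$ be tight. We compare $G_1(K')$ and $G_0(K)$ term by term. By (5.6) and (R1),
$$s(K')\,\mathbf 1\{W_1(K')=\varnothing\}\le s(K)\,\mathbf 1\{W_0(K)=\varnothing\}.$$

Next, suppose $(K'-v,K')$ is $1$-steep. Then
$$\varphi_1(K'-v)=\varphi_0(K)+1>\varphi_1(K).$$
So $K'-v\ne K$, which means $v\in K$. Hence $K-v=K\cap(K'-v)$ lies in $\mathcal L$, and $K-v\trianglelefteq K'-v$. By (5.1) and (5.2),
$$\varphi_0(K)+1=\varphi_1(K'-v)\le\varphi_0(K-v)\le\varphi_0(K)+1.$$
Thus $(K-v,K)$ is $0$-steep, so $v$ also indexes a term of $G_0(K)$. Moreover, $(K-v,K'-v)$ is tight, so (5.6) gives
$$\theta_1(K'-v)\le\theta_0(K-v).$$
Finally,
$$\frac{\alpha_1(K'-v)}{\alpha_1(K')}\le\frac{\alpha_0(K-v)}{\alpha_0(K)}.$$
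For $K'=K$ this is (L1). For $K'=K+c$ it is the instance $\rho_c(K+c)\le\rho_c(K+c-v)$ of (L2).

So every term of $G_1(K')$ is at most the corresponding term of $G_0(K)$. The remaining terms of $G_0(K)$ are nonnegative.

*Step 5: conclusion.* By $(\ast)$ and Steps 3 and 4, every pair $(I,I')$ in the support of $\pi$ satisfies
$$G_1(I')\le G_0(I\cap I')\le G_0(I).$$
Taking expectations and using (5.4) gives $F_{11}/F_{10}\le F_{01}/F_{00}$. ∎

## 6. Proof of Theorem 1.1

Call $x,y,z_0,\dots,z_t$ the *marks*; the first assertion of the theorem is the case $t=0$. Every linear extension counted by $F$ lists the marks in this order. If there is no such extension, there is nothing to prove. Otherwise we may add the relations
$$x<y<z_0<\dots<z_t$$
to $P$ and take the transitive closure, without changing $F$. We may also assume $k',\ell'\le n$, since otherwise $F(k',\ell')=0$.

**A formula for $F$.** Let $Q$ be the subposet of unmarked elements. For a mark $p$ put
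$$A_p=\{v\in Q:v<p\},\qquad B_p=\{v\in Q:v\not>p\},\qquad \mathcal L_p=[A_p,B_p].$$
Both $A_p$ and $B_p$ increase along the chain of marks.

A linear extension of $P$ is obtained from a linear extension of $Q$ by inserting the marks in their order. The only constraint is that the unmarked elements preceding each mark $p$ form an ideal in $\mathcal L_p$. Define functions on the ideals of $Q$ by
$$f(I)=e(I)\,\mathbf 1_{\mathcal L_x}(I),\qquad g_t(I)=e(Q\setminus I)\,\mathbf 1_{\mathcal L_{z_t}}(I),\qquad g_{i-1}=\mathbf 1_{\mathcal L_{z_{i-1}}}\cdot D^{\,d_i-1}g_i\quad(1\le i\le t).$$
Then, for $k,\ell\ge0$,
$$F(k+1,\ell+1)=\sum_{I\in\mathcal L_y}(U^kf)(I)\,(D^\ell g_0)(I).\tag{6.1}$$
We approximate both factors by positive functions to which Sections 4 and 5 apply.

**The right factor.** Call a function *admissible on* an interval $\mathcal L$ if it vanishes outside $\mathcal L$ and, for every $m$, it is a limit of last terms of right sequences of length $m$ on $\mathcal L$. Section 2 gives four facts.

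* The function $I\mapsto e(Q\setminus I)$ is admissible on $[\varnothing,Q]$, by Corollary 2.3.
* Restriction to a subinterval preserves admissibility, by Lemma 2.1.
* A function admissible on $[A,B]$ is admissible on $[\varnothing,B]$, by Lemma 2.4(b).
* If $g$ is admissible on $[\varnothing,B]$, then so is $Dg$, by Lemma 2.2.

By downward induction on $i$, each $g_i$ is admissible on $[\varnothing,B_{z_i}]$.

Choose a right sequence of length $2n+1$ on $[\varnothing,B_{z_0}]$ whose last term is close to $g_0$. Continue it for $n$ more steps by Lemma 2.2, and restrict it to $\mathcal L_y$. Let $\beta_0,\dots,\beta_n$ be the last $n+1$ terms. They form a right sequence, and each is the last term of a right sequence of length $2n+1$. We can make $\beta_\ell$ arbitrarily close to $D^\ell g_0$ on $\mathcal L_y$, simultaneously for all $\ell\le n$.

**The left factor.** By Corollary 2.3 and Lemmas 2.1 and 2.4(a), there is a steady function $\gamma_0$ on $[A_x,B_y]$ arbitrarily close to $f$.

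Adjoin to $Q$ a set $\Delta$ of $n$ new isolated elements. For $\delta>0$, define on $\mathcal N=[A_x,B_y\cup\Delta]$ the function
$$\gamma(J)=\delta^{|\Delta\setminus J|}\,\gamma_0(J\setminus\Delta).$$
It is steady: $\rho_v(J)$ is the same as for $\gamma_0$ at $J\setminus\Delta$ when $v\in Q$, and it equals $\delta$ when $v\in J\cap\Delta$.

Identify $\mathcal L_y$ with the interval $\mathcal L=[A_y\cup\Delta,\,B_y\cup\Delta]$ by $I\mapsto I\cup\Delta$. Put
$$\alpha_k(I)=(U^k\gamma)(I\cup\Delta)\qquad(0\le k\le n),$$
where $U$ now acts in the enlarged poset. Every term of $U^k\gamma$ in which an element of $\Delta$ is removed contains a factor $\delta$. So $\alpha_k\to U^kf$ on $\mathcal L_y$ as $\delta\to0$ and $\gamma_0\to f$.

**Conclusion.** Proposition 4.1 applies to $\gamma$ and each $\beta_\ell$, because $d=|A_y\setminus A_x|+n$ lies between $n$ and $2n$. It shows that $(\alpha_0,\dots,\alpha_n)$ is a left sequence. It also supplies the coupling needed in Proposition 5.1 for the pairs $(\alpha_k,\alpha_{k+1})$ and $(\beta_\ell,\beta_{\ell+1})$.

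Hence the positive numbers $\tilde F(k,\ell)=\sum_I\alpha_k(I)\beta_\ell(I)$ satisfy
$$\tilde F(k,\ell)\,\tilde F(k+1,\ell+1)\le\tilde F(k+1,\ell)\,\tilde F(k,\ell+1)\qquad(0\le k,\ell<n).$$
Multiplying these inequalities over a rectangle and cancelling gives
$$\tilde F(k,\ell)\,\tilde F(k',\ell')\le\tilde F(k',\ell)\,\tilde F(k,\ell')\qquad(0\le k\le k'\le n,\ \ 0\le\ell\le\ell'\le n).$$
By (6.1), the array $\tilde F(k,\ell)$ can be made arbitrarily close to $F(k+1,\ell+1)$. Passing to the limit proves (1.1). ∎
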